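\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\cR}{{\cal R}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cH}{{\cal H}}
\begin{document}
\title{Gravitational Collapse of Domain Walls\\ Below Their Own Thickness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Spherical domain walls of thickness $\epsilon$ and initial radius $r_0\gg\epsilon$ are treated analytically, as solutions of the full Einstein-scalar equations. For weakly gravitating initial data the thin shell approximation is proved to hold almost down to the radius $(\epsilon r_0^2)^{1/3}$, and the collapse is then followed beyond that radius. With a $\lambda\phi^4$ potential, nearly all of the mass forms a black hole even when the Schwarzschild radius is as small as $\epsilon(\epsilon/r_0)^{2/5-\delta}$, for any small $\delta>0$. For bounded potentials such as sine-Gordon the exponent is $2/3$, and this value is optimal for prompt collapse.
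\end{abstract}

\section{Introduction}

A closed domain wall contracts under its tension and may form a black hole. While it is thin it can be described by Israel's junction conditions \cite{israel,ipser}, which are the leading term of a formal expansion in the thickness \cite{gg,bcg}. Garfinkle and Zbikowski \cite{gz} tested this description by simulating a spherical $\lambda\phi^4$ wall released from rest. For the wall they report, they found good agreement and a marginally trapped surface. Later simulations include \cite{ikeda,fullgr}. The rigorous results \cite{jerrard,gj,djm} concern a fixed background metric and walls of bounded Lorentz factor.

A collapsing thin shell of tension $\sigma$ always reaches its Schwarzschild radius, which for weak initial gravity is $R_s=8\pi G\sigma r_0^2$. For a wall of thickness $\epsilon$ this is not clear, because the thin description fails near $R_*=(\epsilon r_0^2)^{1/3}$ \cite{widrow}. The usual criterion for black hole formation is $R_s>\epsilon$; see \cite{krasnov} for a recent use and \cite{fullgr} for a variant based on $R_*$. Vachaspati \cite{vachaspati} noted that it ignores Lorentz contraction. His flat space simulations of sine-Gordon walls gave a peak compactness proportional to $(r_0/\epsilon)^{2.7}$ rather than $(r_0/\epsilon)^2$. See also \cite{dunsky}.

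Here we take the initial data of \cite{gz} and prove that, for large $r_0/\epsilon$, a black hole containing nearly all of the mass forms whenever
\begin{equation}
\epsilon\,(\epsilon/r_0)^{p-\delta}\le R_s\le(\epsilon r_0)^{1/2}.
\label{range}
\end{equation}
The exponent is $p=2/5$ for $\lambda\phi^4$ and $p=2/3$ for bounded potentials. The whole range lies far below $R_*$, and its lower end lies far below $\epsilon$. For bounded potentials we also prove a converse. The resulting threshold has exponent $2+p=8/3$, in agreement with the fit in \cite{vachaspati}.

Near the wall we use a weighted energy in normal coordinates, as in \cite{jerrard}, with a corrected profile, as in \cite{gg,djm}. Below $R_*$ we use weights modelled on the multipliers of Wei and Yang \cite{weiyang} for defocusing waves in $1+1$ dimensions. The estimates at the centre follow Christodoulou's characteristic method \cite{chr}. Section 2 sets up the equations, section 3 states and proves the theorems, and section 4 discusses them.

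\section{Methods}

Write the field as $\phi=\eta f$ and the potential as $V=\eta^2\epsilon^{-2}W(f)$. Use units with $\epsilon=1$, and put $\kappa=8\pi G$ and $q=\kappa\eta^2$. The field equations are
\begin{equation}
\nabla^a\nabla_af=W'(f),\qquad
G_{ab}=q\left[\nabla_af\nabla_bf-g_{ab}\left(\tfrac12\nabla^cf\nabla_cf+W\right)\right].
\end{equation}
We take $W$ smooth, even and nonnegative, with $W>0$ on $(-1,1)$, $W(1)=0$ and $W''(1)>0$. There are two cases:
\begin{itemize}
\item[(i)] $W=\frac12(1-f^2)^2$, the $\lambda\phi^4$ potential, for which $p=2/5$;
\item[(ii)] $W$ and $W''$ bounded, as for sine-Gordon, for which $p=2/3$.
\end{itemize}
The kink $H(z)$ solves $H'=\sqrt{2W(H)}$ with $H(0)=0$. In case (i) it is $\tanh z$. The tension is $\sigma=\eta^2\sigma_0$, where $\sigma_0=\int H'^2dz$. With $L=r_0/\epsilon$ we have $R_s=\sigma_0qL^2$.

Fix $0<\delta\le1/10$ and put $\beta=\delta/30$. We always assume $0<R_s\le L^{1/2}$, so $q\lesssim L^{-3/2}$. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ do not depend on $L$ or $q$, and $o(1)$ refers to $L\to\infty$, uniformly in $q$. A term is \emph{negligible} if it is smaller than every power of $1/L$.

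The data are time symmetric, with $f=H(r-L)$, where $r$ is radial length. We cut off the tails smoothly on unit intervals so that $f=-1$ for $r\le1$ and $f=1$ for $r\ge3L$. This negligible change makes the data smooth at the centre and Schwarzschild near infinity. The Hamiltonian constraint gives area radius $R=r(1+O(qL))$ and total mass $2GM=(1+o(1))R_s$.

\subsection*{Null coordinates}

Define $A$ and the mass function $E$ by
\[
A=\nabla^aR\nabla_aR=1-qE/R .
\]
By Raychaudhuri's equation $R$ decreases along all ingoing light rays. So a sphere is marginally outer trapped when $A=0$, and the metric can be written
\begin{equation}
ds^2=-e^{2\nu}A\,dv^2+2e^\nu dv\,dR+R^2d\Omega^2,
\end{equation}
with $\nu=0$ on the initial slice. Put $b=e^\nu A/2$, $D=\partial_v+b\partial_R$, $\zeta=Rf_R$ and $\theta=RDf$. The field equations become
\begin{gather}
\nu_R=\frac{q\zeta^2}{2R},\qquad b_R=\frac{e^\nu}2\left(\frac{1-A}R-qRW\right),\label{nu}\\
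E_R=\tfrac12A\zeta^2+R^2W,\qquad DE=e^{-\nu}\theta^2+bR^2W,\label{mass}\\
D\zeta+b_R\zeta+\theta/R=\tfrac12e^\nu RW'.\label{wave}
\end{gather}

Let $\cR$ be the set of points of the maximal future development in whose causal past $A>0$. In $\cR$ these equations give $0\le qE\le2GM$, $\nu\le0$ and $0<b\le1/2$. In particular, $R-v/2$ does not increase along future directed causal curves. Where $R\gg R_s$, both $1-A$ and $\nu$ are $O(R_s/R)$.

Let $D_-=\partial_R$ and $D_+=D/b$ be the null derivatives with $D_\pm R=1$, and put
\[
\zeta_\pm=RD_\pm f,\qquad\Phi_\pm=D_\pm\big(R(f+1)\big),\qquad\Psi_\pm=D_\pm\Phi_\pm .
\]
Draw the development in a plane of double null coordinates. The causal past of a point outside $\cR$ contains a \emph{first point}: a point outside $\cR$ whose remaining past lies in $\cR$. We use two known continuation results.
\begin{itemize}
\item A first point off the axis belongs to the development \cite[Theorem 3.1]{higgs}. It is therefore a marginally trapped sphere.
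\item A point of the axis is not a first point if $1/A$, $\Phi_\pm$ and $\Psi_\pm$ are bounded in its past. This is the standard $C^1$ local existence theory \cite{chr}, to which a smooth potential adds only lower order terms (see \cite{malec}).
\end{itemize}

For weights $X,Y\ge0$ define the one-form
\begin{equation}
J=(X\zeta^2+YE_R)(dR-b\,dv)+(Xe^\nu R^2W+Y\,DE)\,dv .
\label{J}
\end{equation}
Its flux through an achronal curve in $\cR$ is nonnegative, and its flux through the axis is zero. For $X=0$ and $Y=1$ it is $dE$, the Kodama current \cite{kodama}. Multiplying (\ref{wave}) by $2\zeta$ and using (\ref{nu}) gives
\[
\partial_v\zeta^2+\partial_R(b\zeta^2-e^\nu R^2W)=-\frac{e^\nu(1-A)}{2R}\zeta^2-\frac{2\zeta\theta}R-2e^\nu RW .
\]
So the flux through the future boundary of a region, minus the flux through its past boundary, is $\iint\operatorname{div}J\,dv\,dR$, where
\begin{equation}
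\begin{split}
\operatorname{div}J={}&\Big(DX-\frac{e^\nu(1-A)}{2R}X\Big)\zeta^2-\frac{2X}R\zeta\theta\\
&-\Big(X_R+\frac{2X}R\Big)e^\nu R^2W+(DY)E_R-Y_R\,DE .
\end{split}
\label{div}
\end{equation}

\subsection*{Coordinates attached to the wall}

Take a radial timelike curve with proper time $\tau$ and acceleration $\alpha$, starting at rest at $r=L$. Let $z$ be signed distance along the geodesics orthogonal to it. Then
\[
ds^2=-n^2d\tau^2+dz^2+R^2d\Omega^2,
\]
with $n=1$ and $n_z=\alpha$ at $z=0$. Put $U=n^{-1}\partial_\tau$ and $\rho=\frac12(Uf)^2+\frac12f_z^2+W$. The Einstein equations are
\begin{gather}
R_{zz}=\frac{1-A}{2R}-\frac q2R\rho,\qquad(UR)_z=-\frac q2Rf_z\,Uf,\label{Rzz}\\
n_{zz}=-n\Big[\frac{1-A}{R^2}+\frac q2\big(f_z^2-(Uf)^2\big)\Big],\label{nzz}\\
\partial_\tau(UR)=n_zR_z-n\Big[\frac{1-A}{2R}+\frac q2R(\rho-2W)\Big].\label{Rtt}
\end{gather}
With $\Gamma=R_z-UR$ we have
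\begin{equation}
dv=e^{-\nu}\Gamma^{-1}(dz+n\,d\tau),\qquad dR-b\,dv=\tfrac12\Gamma(dz-n\,d\tau).
\label{dv}
\end{equation}
Hence $J=P_-(dz-n\,d\tau)+P_+(dz+n\,d\tau)$ where, with $\tilde X=X+AY/2$,
\begin{equation}
\frac{P_-}{R^2}=\frac{\tilde X}{2\Gamma}(Uf-f_z)^2+\frac{Y\Gamma}2W,\qquad
\frac{P_+}{R^2}=\frac{Y\Gamma}4(Uf+f_z)^2+\frac{\tilde X}\Gamma W .
\label{P}
\end{equation}

Let $R_0=R(\tau,0)$. Let $\gamma$ and $-s\gamma$ be the averages of $R_z$ and $UR$ over $|z|\le1/2$; these define a Lorentz factor $\gamma$ and a speed $s$. Put
\[
a=\gamma/R_0,\qquad w=R_0/\gamma^2,\qquad t=\int_0^\tau a\,d\tau,\qquad\xi=1+az .
\]
The \emph{slice} at time $\tau$ is the segment
\[
\xi_0\le\xi\le\tfrac75-\tfrac3{20}s,
\]
where the constant $\xi_0\le1/8$ will be fixed in Lemma \ref{energy}. Norms and the $L^2$ product $\langle\cdot,\cdot\rangle$ are taken on slices. We write $\cC$ for the curve $\xi=1/4$.

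The operator $\cL=-\partial_z^2+W''(H)$ on the line has the positive ground state $H'$, with isolated eigenvalue zero. Put $K(z)=\int_0^zH'^2$. Let $f_1,f_2,f_3$ be exponentially decaying solutions of
\begin{equation}
\cL f_1=-\tfrac32KH',\qquad\cL f_2=-6zH',\qquad\cL f_3=(c_0-12z^2)H'-2f_2' .
\label{correctors}
\end{equation}
The first two right sides are odd, hence orthogonal to $H'$, and $c_0$ is chosen to make the third orthogonal to $H'$. Define
\begin{gather*}
h=f-H(z),\qquad h_1=qf_1+a^2f_2+a^3f_3,\qquad Z=(1+3az)H',\\
\psi=Rh-R_0h_1,\qquad\Pi=U(Rh)-5sa^3R_0f_2 .
\end{gather*}
We fix the curve by prescribing
\begin{equation}
\alpha=-2a+c_0a^3-\langle\psi,Z\rangle/R_0 .
\label{law}
\end{equation}
The right side is a smooth function of the position and velocity of the curve, so this is an ordinary differential equation. Its last term keeps the curve on the wall.

\section{Results}

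Put $R_1=L^{2/3+\beta}$, which exceeds $R_*=L^{2/3}$ by a small power of $L$. Put also $\Delta=L^{-p+\delta/2}$. In all three theorems $L$ is larger than a constant depending on $W$ and $\delta$.

\begin{theorem}\label{thin}
Let $0<R_s\le L^{1/2}$. The curve (\ref{law}) and its slices stay in $\cR$ until the time $\tau_1$ at which $R_0=R_1$. For $0\le\tau\le\tau_1$,
\begin{equation}
\|f-H\|_{H^1}+\|Uf\|_{L^2}=o\big(R_*^3/R_0^3\big),\qquad
R_0^2\big(1+\dot R_0^2\big)^{1/2}=(1+o(1))L^2 .
\label{thinresult}
\end{equation}
\end{theorem}

The thin shell equation used in \cite{gz} conserves $R_0^2(1+\dot R_0^2)^{1/2}-\kappa\sigma R_0^3/4$. Its last term is $o(L^2)$ here, so (\ref{thinresult}) is the thin shell law. Let $v_1$ be the value of $v$ on the curve at $\tau_1$.

\begin{theorem}\label{collapse}
If $L^{-p+\delta}\le R_s\le L^{1/2}$, then the development contains a marginally outer trapped sphere with area radius $(1+o(1))R_s$ and with $v\le v_1+\Delta$.
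\end{theorem}

For a nonnegative potential, such a sphere implies that future null infinity is complete and that there is an event horizon whose radius is at most $2G$ times the final Bondi mass \cite{trapped,higgs}. The ingoing ray to the sphere crosses the horizon at a radius no smaller than that of the sphere. So the final mass is $(1-o(1))M$.

\begin{theorem}\label{converse}
In case (ii), if $R_s\le L^{-2/3-\delta}$, then the solution is regular and $A=1-o(1)$ throughout $v\le v_1+\Delta$, including the axis.
\end{theorem}

\subsection*{The thin wall stage}

We prove Theorem \ref{thin} by a continuity argument. Suppose that on some time interval starting at $0$ the slices lie in $\cR$, that $n>0$, $R\ge\xi_0R_0/2$ and $R_0\ge R_1$, and that
\begin{gather}
N:=\|h\|_{H^1}+\|Uh\|_{L^2}\le aL^{-\beta},\label{boot1}\\
|s-\tanh2t|+\big|\log(\gamma/\cosh2t)\big|+\big|\log(\gamma R_0^2/L^2)\big|\le\tfrac1{10}.\label{boot2}
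\end{gather}
These conditions hold strictly at $\tau=0$. They imply $t\le\log L$, $q/a\lesssim L^{-1/2}$ and
\[
R_0\asymp Le^{-t},\qquad\gamma\asymp e^{2t},\qquad a\asymp e^{3t}/L\lesssim L^{-3\beta},\qquad w\asymp Le^{-5t}.
\]
Put $\cN=(\|\psi\|_{H^1}+\|\Pi\|_{L^2})/R_0$.

\begin{lemma}\label{linear}
Under these assumptions $R=R_0(\xi+o(1))$, $n=3-2\xi+o(1)$, $n_z=-2a(1+O(L^{-\beta}))$ and $\Gamma\asymp\gamma$. The left side of (\ref{boot2}) is $o(1)$, with $s\ge0$ and $0<1-s\lesssim e^{-4t}$. Moreover
\begin{equation}
\psi_\tau=n\Pi+F_1,\qquad\Pi_\tau=(n\psi_z)_z-nW''(H)\psi-\langle\psi,Z\rangle Z+F_2,
\label{system}
\end{equation}
where $F_1$, $\partial_zF_1$ and $F_2$ are $O\big(R_0(a^4+qa+aL^{-\beta}\cN)\big)$ in both $L^2$ and $L^\infty$.
\end{lemma}

\begin{proof}
Since $E\lesssim L^2\asymp aR_0^3$, we have $(1-A)/R^2\lesssim qa$. Up to errors $O(N)$ in $L^1$, both $\rho$ and $f_z^2-(Uf)^2$ equal $H'^2$, while $\rho-2W$ and $f_zUf$ vanish. Integrating (\ref{Rzz}) and (\ref{nzz}) over a slice, whose length is $O(1/a)$, gives
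\begin{equation}
\begin{gathered}
R_z/R_0=a-\tfrac12qK+O(qa(1+|z|)),\qquad UR=-s\gamma+O(q\gamma),\\
n_z=\alpha-\tfrac12qK+O(qa(1+|z|)).
\end{gathered}
\label{geom}
\end{equation}
It follows that $N\lesssim\cN+a^2+q$ and $\cN\lesssim N+a^2+q\lesssim aL^{-\beta}$. Thus $\alpha=-2a(1+O(L^{-\beta}))$, and the first four claims follow.

Now average (\ref{Rtt}) and the identity $\partial_\tau R_z=(nUR)_z$ over $|z|\le1/2$. This gives
\begin{equation}
\dot s=-\alpha(1-s^2)+O(q),\quad\dot\gamma/\gamma=-\alpha s+O(q),\quad\dot R_0/R_0=-sa+O(qa).
\label{ode}
\end{equation}
In the variable $t$ the right sides are $2(1-s^2)$, $2s$ and $-s$, with errors $O(L^{-\beta})$. Hence $s\ge0$, and the left side of (\ref{boot2}) is $O(L^{-\beta}\log L)$. The bound on $1-s$ holds because $\gamma(1-s)$ is the average of $R_z+UR=A/\Gamma$.

By definition $F_1=5nsa^3R_0f_2-\partial_\tau(R_0h_1)$. From (\ref{ode}),
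\[
\dot a/a=3sa+O(q+a^3+\cN),\qquad\partial_\tau(R_0a^2)=R_0a^2\big(5sa+O(q+a^3+\cN)\big),
\]
and the bounds on $F_1$ follow. With $\cH=n_z/n+2R_z/R$, the wave equation reads
\begin{equation}
U^2(Rh)=n^{-1}\big(n(Rh)_z\big)_z-R\big[W'(H+h)-W'(H)\big]+R\cH H'-h\Big(\frac{1-A}R-qRW\Big).
\label{Rh}
\end{equation}
The last term is $O(R_0qa)$. The part of the square bracket that is nonlinear in $h$ contributes $O(R_0N^2)$, and $N^2\lesssim\cN^2+a^4+q^2$. Both are within the bound claimed for $F_2$. By (\ref{geom}),
\[
\cH=\frac\alpha{1+\alpha z}+\frac{2a}{1+az}-\tfrac32qK+O(qa(1+|z|)).
\]
Insert (\ref{law}) and expand. Up to errors of the allowed size,
\begin{align*}
R\cH H'&=R_0\big[-\tfrac32qK-6a^2z+a^3(c_0-12z^2)\big]H'-\langle\psi,Z\rangle(1+5az)H',\\
n^{-1}(nR_0h_1')_z-W''(H)R_0h_1&=-R_0\big(\cL h_1+2a^3f_2'\big).
\end{align*}
By (\ref{correctors}), only the term containing $\langle\psi,Z\rangle$ survives in the sum. Multiplication by $n$ turns its factor $(1+5az)H'$ into $Z+O(aL^{-\beta})$. Finally $\partial_\tau(5sa^3R_0f_2)=O(R_0a^4)$. This proves (\ref{system}).
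\end{proof}

On a curve of constant $\xi\le1$ we have $\dot z=3s(1-\xi)+o(1)$, so the curve is timelike. On the outer edge of the slices,
\begin{equation}
\dot z+n=-\tfrac1{10}-\tfrac9{10}s+\tfrac34s^2+o(1)\le-\tfrac1{20}.
\label{edge}
\end{equation}
So this edge is spacelike, and no signal enters through it. Every ingoing ray in the region covered by the slices can be traced back within that region to the initial slice. In particular the coordinates $(\tau,z)$ are one to one.

We next define the energy of the perturbation. Let $\chi(\xi)$ equal $1$ for $\xi\ge1/2$ and $(2\xi)^{5/2}$ for $2\xi_0\le\xi\le1/2$. On $[\xi_0,2\xi_0]$ let it be linear, with $\chi(\xi_0)=0$. Put $\omega=(3-2\xi)\chi$ and
\[
\cE=\int\omega\rho_\psi\,dz+\tfrac12\langle\psi,Z\rangle^2,\qquad\rho_\psi=\tfrac12\big(\Pi^2+\psi_z^2+W''(H)\psi^2\big).
\]
On the line, $\langle\psi,\cL\psi\rangle+\langle\psi,H'\rangle^2\gtrsim\|\psi\|_{H^1}^2$. Also $W''(H)$ is bounded below by a positive constant for large $|z|$. A slowly varying partition of unity therefore shows that the part of $\cE$ from $|z|\le a^{-1/2}$, together with the last term, is coercive by itself, up to the negligible tails of $Z$. Outside that interval $\rho_\psi$ is positive. Hence
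\[
\cE\asymp\int\omega(\Pi^2+\psi_z^2+\psi^2)\,dz,
\]
with constants independent of $\xi_0$. Where $|\xi-1|\ge1/5$ we have $R^2\rho\asymp\rho_\psi$ up to negligible terms. Define $I$ by
\[
dI/dt=4I+\cE,\qquad I(0)=L^{-2}.
\]
The next lemma controls the radiation inside the wall without assuming that it is small near the axis.

\begin{lemma}\label{interior}
With constants independent of $\xi_0$,
\begin{equation}
\int_{\xi_0\le\xi\le1/4}\rho_\psi\,dz\lesssim\xi_0^{-1-\beta}I .
\label{int1}
\end{equation}
On the part in $\cR$ of the ingoing ray that leaves $\cC$ at time $\tau$,
\begin{equation}
E\lesssim\gamma I,\qquad\int R^{1+\beta}\zeta^2dR\lesssim wR_0^\beta\gamma I,
\label{int2}
\end{equation}
where the right sides are evaluated at $\tau$.
\end{lemma}

\begin{proof}
Fix $\tau$, and let $v_\tau$ be the value of $v$ at $\xi=1/2$ on that slice. Put
\[
y=v_\tau+w(\tau)-v,\qquad u=y+2R,\qquad Y=y^{1+\beta}u^\beta,\qquad X=\beta^2RY/y .
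\]
Since $Du=2b-1\le0$, equation (\ref{div}) gives
\[
\frac{\operatorname{div}J}{(yu)^\beta}\le-\Big[\frac{\beta^3R}y+\frac A2-\beta^2b+\frac{\beta^2}2e^\nu(1-A)\Big]\zeta^2-2\beta^2\zeta\theta-\frac{2\beta y}ue^{-\nu}\theta^2 .
\]
The square bracket is at least $e^\nu(\beta^3R/y+\beta^2/2)\ge e^\nu\beta^3u/2y$. The product of the two diagonal coefficients is thus at least $\beta^4$, so $\operatorname{div}J\le0$.

Consider the part $\xi\le1/2$ of any slice with $\tau'\le\tau$. There (\ref{dv}) gives $y\asymp w(\tau')$, so $X\asymp\xi\gamma^2Y$. By (\ref{P}),
\[
\xi^{1+\beta}Q(\tau')R^2\rho\lesssim P_++P_-\lesssim Q(\tau')R^2\rho,\qquad Q=w^{1+\beta}R_0^\beta\gamma .
\]
Up to constants $Q$ decays as $e^{-(3+6\beta)t}$.

Multiply $J$ by a cutoff in $\xi$ that equals $1$ everywhere inside $\cC$ and vanishes for $\xi\ge1/2$. Integrate over the causal past of the part $\xi\le1/2$ of the slice. The initial flux is negligible, and the derivatives of the cutoff contribute
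\[
O\Big(\int_0^tQ\,\cE\,dt'\Big)\lesssim Q(\tau)I(\tau).
\]
This bounds the flux through the slice and proves (\ref{int1}). Replacing the part $\xi\le1/4$ of the slice by the ingoing ray proves the second bound in (\ref{int2}). The same argument with $X=0$ and $Y=1$ proves the first.
\end{proof}

\begin{lemma}\label{energy}
Put $\cD=L^{-3}e^{9t}+(L^{-2}+q)e^{7t/2}$. If $\xi_0$ is small enough, then $\cN\lesssim\cD$ and $I\lesssim R_0^2\cD^2$. The integral $\int\rho_\psi\,d\tau$ along the outer edge, over a unit interval of $t$, is $O(R_0^2\cD^2)$. On $\cC$ we have $|\Phi_+|\lesssim R_0^2\cD$.
\end{lemma}

\begin{proof}
Differentiate $\cE$ using (\ref{system}). The two terms containing $\langle\psi,Z\rangle$ and $\Pi$ combine to $\langle\psi,Z\rangle\langle(n-\omega)\Pi,Z\rangle$, and $|n-\omega|\lesssim aL^{-\beta}|z|$ for $\xi\ge1/2$. Also $Z_\tau=O(a^2)$. With (\ref{edge}) we obtain, for some $c>0$,
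\begin{equation}
\begin{split}
\dot\cE+c\,\rho_\psi\big|_{\rm edge}\le{}&\int\big[\omega_\tau\rho_\psi+(\omega n_z-n\omega_z)\Pi\psi_z\big]dz\\
&+CR_0\big(a^4+qa+aL^{-\beta}\cN\big)\cE^{1/2}.
\end{split}
\label{dE}
\end{equation}
We have $\xi_z=a$ and $\xi_\tau=3sa(\xi-1)+o(a)$. The interval $|z|\le a^{-1/2}$ therefore contributes $o(a)\cE$ to the integral. On the rest of $\xi\ge2\xi_0$ use $|\Pi\psi_z|\le\rho_\psi$. The integrand is then at most
\[
a\omega\rho_\psi\Big[\frac{6s(1-\xi)}{3-2\xi}+\frac{\chi'}\chi\big(\xi+3(1-s)(1-\xi)\big)+o(1)\Big]
\le a\omega\rho_\psi\Big[2+\frac52+C_0e^{-4t}+o(1)\Big],
\]
where $C_0$ depends on $\xi_0$. On $[\xi_0,2\xi_0]$ we have $\chi'\lesssim\xi_0^{3/2}$. By (\ref{int1}) this interval contributes at most $Ca\xi_0^{1/2-\beta}I$, with $C$ independent of $\xi_0$. Fix $\xi_0$ so that $C\xi_0^{1/2-\beta}\le1/10$.

Put $\cE_1=\cE+I/4$. Then (\ref{int1}) gives $R_0^2\cN^2\lesssim\cE_1$, and (\ref{dE}) gives
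\[
d\cE_1/dt\le\big(\tfrac{49}{10}+C_0e^{-4t}\big)\cE_1+CR_0^2(a^6+q^2).
\]
Initially $\psi=-R_0h_1$ and $\Pi=0$, so $\cE_1(0)\lesssim L^2(L^{-2}+q)^2$. Gronwall's inequality yields $\cE_1\lesssim R_0^2\cD^2$. Integrating (\ref{dE}) then gives the bound on the edge.

For the last claim put $\Lambda=\Pi+\psi_z$. By (\ref{system}),
\[
(\partial_\tau-n\partial_z)\Lambda=n_z\Lambda+O(R_0\cD).
\]
The integrating factor along an ingoing ray is comparable to $\gamma$. Therefore
\[
\gamma|\Lambda|\lesssim L\cD(0)+\int_0^tR_0^2\cD\,dt'\lesssim R_0^2\cD .
\]
On $\cC$ we have $\Phi_+=\Gamma\Lambda/A$ up to a negligible term.
\end{proof}

Lemma \ref{energy} gives $N\lesssim\cD+a^2+q\lesssim aL^{-3\beta}$, which improves (\ref{boot1}). It remains to exclude a singularity produced at the axis by radiation running ahead of the wall.

\begin{lemma}\label{axis}
Let $\Omega$ be the part of $\cR$ with $v\le\bar v$, or the portion of that set inside $\cC$, and suppose $R\lesssim L$ in $\Omega$. Let $1\le S\le L^2$ and $qS^2\lesssim L^{-\beta}$. Assume that
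\begin{itemize}
\item[(a)] $\Phi_\pm=o(S)$ on the initial slice in $\Omega$, and $\Phi_+=o(S)$ on $\cC$ if $\cC$ bounds $\Omega$;
\item[(b)] $\int R\sqrt W\,|dR|=o(S)$ along every radial light ray in $\Omega$;
\item[(c)] $E\lesssim SL^{-\beta}$ in case (i), and $E\lesssim S^2$ in case (ii).
\end{itemize}
Then $A=1-o(1)$ in $\Omega$, and its ingoing rays reach the axis within $\cR$.
\end{lemma}

\begin{proof}
Put $k=b_R/b$. Then $[D_-,D_+]=-k(D_+-D_-)$, and (\ref{mass}) and (\ref{wave}) give
\begin{equation}
\begin{gathered}
D_\mp\Phi_\pm=T_\pm:=-k\zeta_\pm+RW'/A,\qquad D_\mp\Psi_\pm=D_\pm T_\pm-k(\Psi_\pm-T_\pm),\\
D_\pm E=\tfrac12A\zeta_\pm^2+R^2W .
\end{gathered}
\label{transport}
\end{equation}
On the axis $\Phi_-=\Phi_+$ and $\Psi_-=-\Psi_+$. Let $S_1\ge S^2$ be a large fixed power of $L$. Below, $L^C$ denotes powers that do not depend on the choice of $S_1$.

The initial values of $\Psi_\pm$ are $O(L^C)$. On an ingoing ray between the initial slice and $\cC$, the field $f$ is bounded, $R\gtrsim R_1$, and $\int|k||dR|\lesssim R_s/R_1$. So (\ref{transport}) gives $|\Psi_+|\le L^C$ on $\cC$.

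Increase $\bar v$ continuously, assuming $A\ge1/2$, $|\Phi_\pm|\le S$ and $|\Psi_\pm|\le S_1$. Integrate $D_+(R(f+1))=\Phi_+$ and $D_\pm(R\zeta_\pm)=R\Psi_\pm$ from the axis or the initial slice. This gives
\[
|f|\lesssim S,\qquad|\zeta_\pm|\lesssim\mu:=\min(S,RS_1),\qquad|D_\pm\zeta_\pm|\lesssim S_1 .
\]
By (c), $\int_0^RR^2W\,dR$ is $O(\min(R^3S^4,S))$ in case (i) and $O(\min(R^3,S^2))$ in case (ii). In both cases $E\lesssim R\mu^2$, so $1-A\lesssim qS^2=o(1)$. Splitting at $R=1/S$ in case (i), and at $R=1$ in case (ii), also gives $\int RW|dR|\lesssim S^2$. Hence along every ray
\[
|k|\lesssim\bar k:=q(\mu^2/R+RW),\qquad\int\bar k\,|dR|\lesssim qS^2\log L=o(1).
\]

In case (ii), $|W'|\lesssim\sqrt W$. In case (i), $|W'|\lesssim\sqrt W+W^{3/4}$. In that case, splitting at $R_c=L^{-\beta}/S$ and using H\"older's inequality gives
\[
\int RW^{3/4}|dR|\lesssim R_c^2S^3+(\sup E)^{3/4}R_c^{-1/4}\lesssim SL^{-\beta/2}.
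\]
So (b) gives $\int|T_\pm||dR|=o(S)$ in both cases. Integrating first along ingoing rays and then along outgoing rays yields $\Phi_\pm=o(S)$.

Finally $|D_\pm A|\lesssim\bar k$, and so $|D_\pm k|\lesssim q\mu^2/R^2+L^C$. Thus
\[
|D_\mp\Psi_\pm|\lesssim\bar k\,(S_1+L^C)+L^C .
\]
The same two integrations give $|\Psi_\pm|\le o(S_1)+L^C=o(S_1)$. All three assumptions are improved, and the continuation results of section 2 finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thin}]
Define $m$ by $L^m=\max(R_s,L^{-p+\delta})$, so that $q\lesssim L^{m-2}$. Let $v_c$ be the value of $v$ on $\cC$ when $w$ first equals $c_1L^m$, or at the end of the time interval if that comes first. Since $dv/dt\asymp w$ on $\cC$, we can fix $c_1$ so small that
\begin{equation}
v\le v_c+L^m/4\quad\hbox{on }\cC .
\label{vc}
\end{equation}

We apply Lemma \ref{axis} inside $\cC$, with $\bar v=v_c$ and $S=L^{1-m/2-\beta}$. On the ray leaving $\cC$ at time $\tau$, Lemmas \ref{interior} and \ref{energy} give $E\lesssim L^2\cD^2$. Along that ray, and along any outgoing ray that ends on it, the Cauchy--Schwarz inequality gives
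\begin{equation}
\int R\sqrt W\,|dR|\lesssim L\cD R_0^{1/2}\le R_0^2\cD .
\label{CS}
\end{equation}
Up to constants, $R_0^2\cD$ and $L^2\cD^2$ increase with $t$, and $e^{5t}\lesssim L^{1-m}$ for $v\le v_c$. Writing $m_+=\max(m,0)$, we find
\begin{align*}
R_0^2\cD/L^{1-m/2}&\lesssim L^{-(6+9m)/10}+L^{m_++(2m-7)/10},\\
L^2\cD^2/L^{1-m/2}&\lesssim L^{-(14+31m)/10}+L^{2m_+-(16+9m)/10}.
\end{align*}
The first line is $O(L^{-2\beta})$ for $-2/3+\delta\le m\le1/2$. This verifies (a) and (b), and also (c) in case (ii). The second line is $O(L^{-2\beta})$ for $-2/5\le m\le1/2$, which verifies (c) in case (i). Thus there is no first point inside $\cC$ with $v\le v_c$.

Every other point in the past of the slices has $R\gtrsim R_1\gg R_s$, by (\ref{vc}) and the monotonicity of $R-v/2$. There $A\ge1/2$, so again there is no first point. Hence the slices remain in $\cR$ at the end of the time interval.

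All the assumptions have now been improved, so they persist until $R_0=R_1$. Equation (\ref{thinresult}) follows from (\ref{boot1}), (\ref{ode}) and Lemma \ref{linear}.
\end{proof}

\subsection*{The collapse below $R_*$}

From here on we make no assumption about the shape of the field. We show only that its energy stays in a short interval of advanced time.

Let $v_0$ be the value of $v$ on $\cC$ at $\tau_1$, and put
\[
w_1=w(\tau_1)\asymp L^{-2/3+5\beta},\qquad x=v-v_0+w_1 .
\]
Let $\cS$ be the spacelike curve formed by the part $\xi\ge1/4$ of the last slice and the outer edge of all the slices. By (\ref{dv}) and (\ref{edge}), a point of $\cS$ with time $\tau$ has $x\asymp w(\tau)$ and $R\asymp R_0(\tau)$. Note also that $\cD(\tau_1)\lesssim L^{-9\beta}$.

\begin{proof}[Proof of Theorem \ref{collapse}]
Let $R_3/R_s$ be any fixed number in $[1/2,1)$. Let $\cB$ consist of the points of $\cR$, on the future ingoing rays from $\cS$, with
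\[
x\le\Delta,\qquad R-x/2\ge R_3 .
\]
In $\cB$ we have $x/R\lesssim L^{-\delta/2}$.

Consider the past of $\cB$ inside $\cC$. Its part with $v\le v_c$ was treated above. Where $v_c\le v\le v_0$, inequality (\ref{vc}) gives $R\ge3R_s/8$, while $qE\lesssim R_s\cD^2=o(R_s)$. So this past contains no first point. A first point in the closure of $\cB$ is a marginally trapped sphere with $R_3\le R=qE\le2GM$ and $v\le v_1+\Delta$. It suffices to show that one exists. Suppose not. Then the ray $x=\Delta$ reaches $R=R_3+\Delta/2$ within $\cR$.

\emph{The weights.} Put $R_2=L^{2/3-\beta}$ and
\[
Y=\Big(\frac x{w_1}\Big)^\beta\exp\int_{R_1}^Rj\,\frac{dR}R,\qquad X=\frac{\ell RY}x,\qquad B=\frac{\ell\vartheta Y}x .
\]
The functions $j$, $\ell$ and $\vartheta$ depend only on $R$. We take $j=2\beta$ for $R>R_2$, and $(\ell,\vartheta)=(\beta,0)$ for $R\ge2R_2$. For $R\le R_2$ we take
\[
(j,\ell,\vartheta)=
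\begin{cases}(\beta/4+\beta^2,\ \beta,\ 1/2)&\text{in case (i)},\\(2\beta^2,\ \beta^2,\ 0)&\text{in case (ii)}.\end{cases}
\]
On $[R_2,2R_2]$ we interpolate $\ell$ and $\vartheta$ by fixed smooth monotone functions of $R/R_2$. Everywhere, with a margin independent of $L$,
\begin{equation}
\ell(1-\vartheta)^2<(1-\beta)j .
\label{definite}
\end{equation}
For $x=\Delta$ and $R\ge R_3\gtrsim L^{-p}$ we have $Y\gtrsim L^{\beta d}$, where
\[
d=\Big(\frac23-p+\frac\delta2-5\beta\Big)-4\beta-\frac{j(R_3)}\beta\Big(\frac23+p\Big).
\]
In case (i) the leading terms cancel because $\frac23-\frac25=\frac14(\frac23+\frac25)$. This is the origin of the exponent $2/5$. In both cases $d\ge\delta/2-12\beta=3\beta$, so
\begin{equation}
Y\gtrsim L^{3\beta^2}\quad\hbox{on }x=\Delta .
\label{gain}
\end{equation}

\emph{The divergence.} Add to $J$ the one-form
\[
J'=BfR\,\big[\zeta(dR-b\,dv)-\theta\,dv\big].
\]
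The wave equation is equivalent to $\partial_v(R\zeta)+\partial_R(R\theta+bR\zeta)=e^\nu R^2W'$, so
\[
\operatorname{div}J'=B(2\zeta\theta+e^\nu R^2fW')+fR(\zeta\,DB+\theta B_R).
\]
This term occurs only in case (i), where $fW'=4W+2(f^2-1)$.

Take a point of $\cB$, and assume for the moment that $|\nu|\le L^{-\beta}$ in its past within $\cB$. Using (\ref{div}) and $x/R=o(1)$ we get
\begin{equation}
\begin{split}
\frac xY\operatorname{div}(J+J')\le{}&-(1-\beta-o(1))\,\ell\frac Rx\zeta^2-2\ell(1-\vartheta)\zeta\theta-j\frac xR\theta^2\\
&+\big[\beta-\ell(3+j-4\vartheta)+o(1)\big]R^2W+F .
\end{split}
\label{bulk}
\end{equation}
Here $F=0$ except in case (i) with $R\le2R_2$, where
\[
|F|\lesssim R^2|f^2-1|+|f|\,(R|\zeta|/x+|\theta|).
\]
By (\ref{definite}), the first line on the right of (\ref{bulk}) is at most $-c(R\zeta^2/x+x\theta^2/R)$ with $c>0$. The coefficient of $R^2W$ is at most $-\beta j/2$, except in case (ii) with $R\le2R_2$. There $R^2W\lesssim R^2$.

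In case (i) we have $f^4\lesssim W+1$. So for any fixed $c'>0$,
\begin{equation}
R^2|f^2-1|+Rf^2/x\le c'R^2W+C(R^2+x^{-2}).
\label{absorb}
\end{equation}
Together with Cauchy's inequality, this lets the negative terms absorb $F$. In both cases we conclude that
\[
\operatorname{div}(J+J')\lesssim\Theta/x,\qquad\Theta:=Y(R^2+x^{-2})\,{\bf 1}_{R\le2R_2}.
\]
In the same way, (\ref{absorb}) shows that the flux density of $J'$ on a light ray is at most half that of $J$ plus an error. The error is $O(\Theta)\,dR$ on ingoing rays and $O(R\Theta/x)\,dv$ on outgoing rays. Since $Y\le L^\beta$ for $R\le2R_2$, the bulk and boundary errors all integrate to
\[
O\big(L^\beta(R_2^3+R_2/w_1^2)\log L\big)=o(L^2).
\]

\emph{The incoming flux.} On $\cS$ we have $J'=0$ and $X\asymp\gamma^2Y$, so $P_\pm\lesssim Y\gamma R^2\rho$. On the last slice $Y\asymp1$, and the flux is $O(\gamma R_1^2)=O(L^2)$. On the outer edge $Y\lesssim(R_0/R_1)^{7\beta}$. By Lemma \ref{energy}, a unit interval of $t$ there contributes $O(L^2(R_0/R_1)^{7\beta}\cD^2)$, and the sum is $O(L^2\cD(\tau_1)^2)$. On the ray $v=v_0$, the bounds (\ref{int2}) give a flux
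\[
O\big((R_1/R_3)^\beta L^2\cD(\tau_1)^2\big)=o(L^2).
\]
Now integrate over the past, within $\cB$, of the chosen point. Along the ingoing ray from $\cS$ to that point we obtain
\begin{equation}
\int(X\zeta^2+YE_R)\,dR\lesssim L^2 .
\label{main}
\end{equation}
Since $x/Y$ increases with $x$, (\ref{gain}) gives $x/Y\lesssim\Delta$. Then (\ref{nu}) and (\ref{main}) give
\[
|\nu|\lesssim R_s/R_1+qL^2\Delta/R_3^2\lesssim L^{-\delta/2}.
\]
This improves the assumption on $\nu$. By continuity, (\ref{main}) holds throughout $\cB$.

\emph{The mass.} By (\ref{gain}) and (\ref{main}), $E$ decreases by only $o(L^2)$ along the ray $x=\Delta$ in $\cB$. This ray starts at the outer end of a slice. Integrating
\[
E_z=R^2(\rho R_z-f_z\,Uf\,UR)
\]
across that slice, and using Lemma \ref{linear}, shows that $E\ge(1-o(1))\sigma_0L^2$ at its outer end. Hence at $R=R_3+\Delta/2$ we have
\[
qE\ge(1-o(1))R_s>R .
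\]
This means $A<0$ at a point of $\cR$, a contradiction. Since $R_3/R_s<1$ was arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
Apply Lemma \ref{axis} to the whole region $v\le v_1+\Delta$, with $S=L^{4/3+\delta/4}$. Then $qS^2\lesssim L^{-\delta/2}$. Conditions (a) and (c) hold because $|\Phi_\pm|\lesssim L$ initially and $E\lesssim L^2$. To check (b), divide each ray into three parts.

On the slices, $\sqrt W\lesssim e^{-c|z|}+\cD$ and $|dR|\lesssim\gamma|dz|\asymp\gamma\,d\tau$. This part contributes $O(\sup(\gamma R_0+R_0^2\cD))=O(R_1^2)$. Inside $\cC$, with $v\le v_0$, the bound (\ref{CS}) again gives $O(R_1^2)$. To the future of $\cS$ we have $R\lesssim(\Delta L^4)^{1/5}=L^{2/3+\delta/10}$. There the Cauchy--Schwarz inequality and $E\lesssim L^2$ give $O(L^{4/3+\delta/20})$. All three contributions are $o(S)$.
\end{proof}

\section{Conclusions}

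For large, weakly gravitating walls, the agreement seen numerically in \cite{gz} between a thick wall and a thin shell is now a theorem. It persists up to Lorentz factors of nearly $(r_0/\epsilon)^{2/3}$. The thin shell prediction for the outcome, a black hole with the mass of the wall, holds throughout the range (\ref{range}), although the horizon forms far below $R_*$. In particular, neither $R_s>\epsilon$ nor $R_s>R_*$ is necessary for black hole formation.

For bounded potentials, Theorems \ref{collapse} and \ref{converse} place the threshold for prompt collapse at $\kappa\eta^2=(\epsilon/r_0)^{8/3+o(1)}$. Here prompt means $v\le v_1+\Delta$; a later collapse is not excluded. For $\lambda\phi^4$ the threshold is at most $(\epsilon/r_0)^{12/5-o(1)}$, and we have not shown that $12/5$ is optimal.

The results are asymptotic in $r_0/\epsilon$ and assume spherical symmetry. They do not cover the particular strongly gravitating wall simulated in \cite{gz}. Simulations at large $r_0/\epsilon$ could indicate whether the two classes of potential really have different exponents.

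\end{document}
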